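\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}\def\C{{\mathbb C}}
\def\OO{{\mathcal O}}\def\cR{{\mathcal R}}\def\cD{{\mathcal D}}
\def\al{\alpha}\def\la{\lambda}\def\f{\varphi}\def\s{\sigma}\def\p{\partial}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\theoremstyle{plain}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}[Prop]{Lemma}
\newtheorem{Cor}[Prop]{Corollary}
\newtheorem*{Moser}{Theorem (Moser)}
\newtheorem*{Baker}{Theorem (Baker, Feldman)}
\theoremstyle{remark}
\newtheorem*{Rem}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Birkhoff's stability problem]{Around Birkhoff's stability problem for maps in closed form}
\author{Claude}
\date{Autonomous unpublished manuscript}

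\begin{abstract}
We study the Lyapunov stability of an elliptic fixed point of an area preserving map, with no twist condition and no arithmetic condition on its irrational rotation number.

We show that the point is always stable if the map is algebraic or, more generally, Noetherian. This class contains the maps built from the elementary functions. The reason is an alternative: either some Birkhoff invariant is non-zero, or the map is analytically conjugate to a rotation, even if the rotation number is Liouville.

In particular, every irrationally elliptic periodic orbit of a conservative H\'enon map, of the standard map, or of an algebraic billiard is stable.

In an arbitrary analytic family with finitely many parameters, instability can occur for at most countably many irrational rotation numbers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let
\begin{equation}\label{ff}
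f(x,y)=R_\al(x,y)+\OO^2(x,y)
\end{equation}
be a real analytic area preserving map defined near $0\in\R^2$, where $R_\al$ is the rotation of angle $2\pi\al$. We call $\al$ the {\it rotation number} and $\la=e^{2\pi i\al}$ the {\it multiplier}. The origin is {\it irrationally elliptic} if $\al\notin\Q$. It is {\it stable} if each of its neighborhoods contains an invariant neighborhood. For a periodic orbit, these words refer to the return map.

When $\al\notin\Q$, the map is formally conjugate to its Birkhoff normal form (BNF), which rotates each circle about the origin. We say that $f$ is {\it twist} if the BNF is not linear. We say that $f$ is {\it linearizable} if it is conjugate to $R_\al$ by a real analytic germ.

Birkhoff \cite{Bi} raised the problem of whether this formal stability implies true stability. The answer is yes if $f$ is twist (Moser \cite{M}). It is also yes if $\al$ is Diophantine or, more generally, a Bruno number, because $f$ is then twist or linearizable (R\"ussmann \cite{R1,R2}; see \cite{FK} for smooth maps). For Liouville $\al$ the answer is no. Unstable examples were constructed by Anosov and Katok \cite{AK} in the smooth category, and by Berger \cite{Be} in the analytic category.

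These examples are limits of infinitely many conjugations. They leave the problem open for the maps that one writes down in practice. For a given orbit of such a map one may compute a Birkhoff invariant. But we know of no earlier result that covers all the irrationally elliptic periodic orbits of, say, the standard map. Holomorphic dynamics might even suggest a negative answer, since there the polynomial $\la z+z^2$ is already non-linearizable for very Liouville $\al$.

We obtain the following results. The precise formulations are in Section \ref{sStat}.

\begin{itemize}
\item[(i)] If $f$ is Noetherian, for instance algebraic or elementary, and $\al$ is any irrational number, then $f$ is twist or linearizable. Hence it is stable.
\item[(ii)] If an analytic family, parametrized by its rotation number, has a linear BNF throughout, then all its members are linearizable, whatever their rotation numbers.
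\item[(iii)] In any analytic family with finitely many parameters, the irrational rotation numbers of the unstable members form a countable set.
\item[(iv)] For H\'enon maps and standard maps, every elliptic periodic orbit with a Liouville rotation number is twist.
\item[(v)] The conclusion of (i) holds for an oscillator of irrational frequency with a time periodic polynomial perturbation.
\end{itemize}

Our proof of (ii) resembles an argument of Eliasson, Fayad and Krikorian \cite{EFK}. They let the frequency be a free variable, and they collect the obstruction to a conjugacy in a counter term, plus a remainder carried by the almost resonant modes. The jets of the counter term are given by the BNF. A degenerate BNF therefore makes an analytic function vanish identically, and this yields an analytic family of invariant tori. They argue along the actions, at a fixed Diophantine frequency.

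For (ii) we argue along the frequency. At each order the counter term is a meromorphic function of $\al$, and its residue at a rational number is the sum of the {\it squares} of the resonant coefficients. If the counter term vanishes identically, then so do all these coefficients. Each small divisor then divides its numerator, and the quotient can be estimated on a contour in the complex $\al$-plane.

Point (i) is about a single map, so a family has to be found. If $\la$ is algebraic, then $\al$ is Diophantine by Baker's theorem and no family is needed. If $\la$ is transcendental, it can be moved without breaking any algebraic relation between the Taylor coefficients of $f$. The linearity of the BNF consists of such relations. For a Noetherian map the deformed series converge, and (ii) applies.

Several ingredients are borrowed. The poles of the BNF at resonances are classical, and Fayad \cite{F} exploits them to produce divergent normal forms. Complex rotation numbers go back to Arnol'd \cite{A}. Holomorphic dependence on a parameter is used in small divisor problems by Il'yashenko \cite{I} and P\'erez-Marco \cite{PM}. Baker's theorem is a standard way to verify a Diophantine condition, see for example \cite{Mc}. The iteration in Section \ref{sProof} is that of Bruno \cite{Br} and R\"ussmann \cite{R2}.

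\section{Statements}\label{sStat}

\subsection{Noetherian maps are twist or linearizable}
A real analytic germ at a point of $\R^n$ is {\it Noetherian} if it belongs to a finitely generated $\R$-algebra of analytic germs that contains the coordinates and is closed under partial differentiation (cf. \cite{GK}). A map is Noetherian if its components are.

This class contains the analytic algebraic functions, as well as $\exp$, $\log$, $\sin$ and $\cos$. It is closed under the field operations, composition and the implicit function theorem (see the Appendix). All real constants are allowed.

\begin{Main}\label{mA}
Let $f$ be a Noetherian germ of $(\R^2,0)$ that preserves an area form $\rho\,dx\wedge dy$, with $\rho$ Noetherian. If the origin is irrationally elliptic, then $f$ is either twist or linearizable. In both cases the origin is stable, and it is surrounded by arbitrarily small invariant curves.
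\end{Main}

The return map of a periodic orbit is a finite composition, so we get the following.

\begin{Cor}\label{cEx}
Every irrationally elliptic periodic orbit is stable for each of the following systems:
\begin{itemize}
\item[(a)] a polynomial, rational or algebraic area preserving map that is analytic along the orbit;
\item[(b)] the standard map $(x,y)\mapsto(x+y+k\sin x,\,y+k\sin x)$, for every $k\in\R$;
\item[(c)] a planar billiard whose boundary is a regular Noetherian arc (for instance an analytic algebraic arc) near each reflection point, the reflections being transversal.
\end{itemize}
\end{Cor}

A map with a stable periodic point has no dense orbit. Thus the transitive maps of the disc and of the sphere in \cite{AK,Be}, which have an irrationally elliptic fixed point, have no algebraic counterpart.

\begin{Rem}
Hyperbolic points are unstable, and when $\la$ is a root of unity the stability of an analytic germ is decided by a criterion of Sim\'o \cite{Si}. Theorem \ref{mA} settles the one remaining case for Noetherian maps. By \cite{Be}, ``Noetherian'' cannot be replaced by ``analytic''.
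\end{Rem}

\begin{Rem}
It is essential that $f$ be real. The rational map
$$(z,w)\mapsto\Big(\la z+z^2,\ \frac{w}{\la+2z}\Big)$$
preserves $dz\wedge dw$ and is formally linearizable. It is not analytically linearizable when $\la z+z^2$ is not.
\end{Rem}

\subsection{Analytic families}
A family of germs $f_t$, $t\in M$, is {\it analytic} if $f_t(x,y)$ is real analytic in a neighborhood of $M\times\{0\}$. In this subsection no Noetherian hypothesis is made.

\begin{Main}\label{mB}
Let $J$ be an open interval and let $f_\al$, $\al\in J$, be an analytic family of area preserving germs of the form \eqref{ff}. Suppose that the set of irrational $\al$ for which $f_\al$ is not twist has an accumulation point in $J$. Then $f_\al$ is linearizable for every $\al\in J$, rational or not.
\end{Main}

\begin{Main}\label{mC}
Let $f_t$, $t\in M$, be an analytic family of area preserving germs with $|\tr Df_t(0)|<2$, where $M$ is a second countable analytic manifold. There is a countable set $E\subset\R$ such that every $f_t$ whose rotation number is not in $E\cup\Q$ is twist or linearizable, hence stable.
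\end{Main}

Theorem \ref{mC} applies to the Poincar\'e maps of an analytic Hamiltonian with two degrees of freedom and finitely many parameters, such as the planar circular restricted three body problem. Indeed, an irrationally elliptic orbit continues analytically in the energy and the parameters, and countably many such local families contain all these orbits. So, outside one countable set of rotation numbers, every elliptic periodic orbit is stable within its energy level. R\"ussmann's theorem leaves out an uncountable dense set.

\subsection{H\'enon maps and standard maps}
By a {\it H\'enon map} we mean a finite composition of maps $(x,y)\mapsto(p(x)-y,x)$, where the $p$ are real polynomials of degree at least $2$. By a {\it standard map} we mean a map
$$(x,y)\mapsto(x+y+V(x),\,y+V(x))$$
of $(\R/2\pi\Z)^2$, where $V$ is a real trigonometric polynomial.

\begin{Main}\label{mD}
An elliptic periodic orbit of a H\'enon map or of a standard map is twist whenever its multiplier is transcendental. This is the case if its rotation number is Liouville.
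\end{Main}

\subsection{Periodically forced oscillators}

\begin{Main}\label{mE}
Let $H=\frac\omega2(x^2+y^2)+K$, where $K\in\OO^3(x,y)$ is a real polynomial in $x,y,\cos\theta,\sin\theta$, and $\theta$ is the time. If $\omega\notin\Q$, then the time $2\pi$ map of $H$ is twist or linearizable. In particular the zero solution is stable.
\end{Main}

Some questions remain. We do not know whether the set $E$ can be taken empty for Poincar\'e maps of algebraic flows, which need not be Noetherian. Nor do we know whether a H\'enon map can be linearizable at an irrationally elliptic point with algebraic multiplier. We make no claim in higher dimension, where invariant tori no longer confine the orbits; see \cite{F,FPSS} for instability results there.

\subsection{Plan of the paper}
In Section \ref{sBNF} we compute the counter term at the first order where it is quadratic. In Section \ref{sFam} we state a linearization theorem with the frequency as a complex parameter, and deduce Theorems \ref{mB} and \ref{mC}. Theorem \ref{mA} is proved in Section \ref{sDef}, and Theorems \ref{mD} and \ref{mE} in Section \ref{sEx}. The linearization theorem is proved in Section \ref{sProof}. The Appendix contains the facts we need on Noetherian germs.

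\subsection{Notations}
We use the coordinates $z=(x+iy)/\sqrt2$ and $w=(x-iy)/\sqrt2$, in which $R_\al$ becomes
$$L(z,w)=(\la z,\la^{-1}w).$$
The polydisc $\{|z|,|w|<r\}$ is denoted by $\Delta_r$, and $\C^2$ carries the maximum norm.

We write $\OO^n$ for the formal series without terms of degree less than $n$. If $P$ is a series, then $P_n$ is its homogeneous part of degree $n$ and $P^{\le n}$ is its truncation at degree $n$. Its {\it mean value} $[P]$ is the sum of those of its terms that are powers of $zw$.

For a $\C^2$-valued series $g=(g^+,g^-)$ we set
$$\cD g=L^{-1}\circ g\circ L-g.$$
This operator multiplies the coefficient of $z^jw^k$ in $g^\pm$ by $\la^\mu-1$, where $\mu=j-k\mp1$. The monomial is {\it resonant} if $\mu=0$.

Let $\cR$ be $\C$ or a ring of holomorphic functions of $\al$ containing $\la^{\pm1}$. A formal map $f=L+\OO^2$ is {\it formally linearizable over} $\cR$ if $f\circ h=h\circ L$ for some $h=\id+\OO^2$ with coefficients in $\cR$. For $\cR=\C$ we omit the ring. In that case it is equivalent to ask that $f$ be formally conjugate to some linear map.

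A real number $\al$ is {\it Diophantine} if $\dist(m\al,\Z)\ge\gamma m^{-\tau}$ for some $\gamma,\tau>0$ and all $m\ge1$. An irrational number that is not Diophantine is {\it Liouville}.

\section{The Birkhoff normal form and its counter term}\label{sBNF}

\subsection{The normal form}
Let
$$\{A,B\}=A_xB_y-A_yB_x=-i(A_zB_w-A_wB_z).$$
For $P\in\OO^3$, let $\f_P$ be the formal time one map of the vector field $X_P=(P_y,-P_x)$. Every formal area preserving map $\id+\OO^2$ equals $\f_P$ for a unique $P\in\OO^3$. The coefficients of $P$ are polynomials over $\Q$ in those of the map. We have
\begin{equation}\label{bch}
\f_A\circ\f_B=\f_{A+B+\frac12\{A,B\}+\cdots},\qquad
L^{-1}\circ\f_A\circ L=\f_{A\circ L},
\end{equation}
where the dots stand for iterated brackets of three or more terms.

If $\al\notin\Q$, the map \eqref{ff} is formally conjugate to $L\circ\f_N$, where
$$N=\sum_{j\ge2}\beta_j(zw)^j.$$
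This is the BNF. Each {\it Birkhoff invariant} $\beta_j$ is a polynomial in finitely many of the Taylor coefficients of $f$, in $\la^{\pm1}$, and in finitely many of the numbers $(\la^m-1)^{-1}$. Thus $f$ is twist if and only if $N\ne0$. We recall the following result from \cite{M} and \cite[\S34]{SM}.

\begin{Moser}
If $\al\notin\Q$ and $N\neq0$, then every neighborhood of the origin contains an invariant closed curve surrounding it. In particular the origin is stable.
\end{Moser}

\subsection{Formally linearizable maps}

\begin{Lem}\label{lHom}
Let $f=L\circ(\id+F)$, with $F\in\OO^{m+1}$ and $m\ge1$, be formally linearizable over $\cR$. Then $F^{\le2m}=\cD g$ for a polynomial $g\in\OO^{m+1}$ with coefficients in $\cR$. In particular $F^{\le 2m}$ contains no resonant monomial.
\end{Lem}

\begin{proof}
Let $f\circ h=h\circ L$. Truncating at degree $m$, we see that $h^{\le m}$ commutes with $L$. Hence $h\circ(h^{\le m})^{-1}$ also linearizes $f$. It has the form $\id+g$ with $g\in\OO^{m+1}$, and the conjugacy equation reads
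$$\cD g=F\circ(\id+g)=F+\OO^{2m+1}.$$
Now truncate at degree $2m$.
\end{proof}

\begin{Cor}\label{cMean}
If $L\circ\f_P$ is formally linearizable and $P\in\OO^l$, $l\ge3$, then $[P_j]=0$ for all $j\le2l-3$.
\end{Cor}

\begin{proof}
We have $\f_P=\id+X_P+\OO^{2l-3}$, and the resonant part of $X_P$ is $X_{[P]}$. Apply Lemma \ref{lHom} with $m=l-2$.
\end{proof}

Applying this to the lowest term of $N$, we see that for $\al\notin\Q$ {\it the map $f$ is formally linearizable if and only if it is not twist}.

\subsection{The counter term}
Let $f=L\circ\f_P$ with $P\in\OO^n$, $n\ge3$. Write
\begin{equation}\label{Pn}
P_n=\sum_{|m|\le n}a_me_m,\qquad e_m=z^{(n+m)/2}w^{(n-m)/2},
\end{equation}
with the convention that $a_m=0$ if $n-m$ is odd. If $P$ is real, then $a_{-m}=\overline{a_m}$. Let $c$ be the coefficient of $(zw)^{n-1}$ in $P$, and put
\begin{equation}\label{Lam}
\Lambda=c+\frac n2\sum_{m=1}^n m\cot(\pi m\al)\,a_ma_{-m}.
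\end{equation}
This is the counter term of degree $2n-2$: it is the resonant coefficient that remains in that degree once $P_n$ has been removed.

\begin{Prop}\label{pCounter}
If $\al\in\R\setminus\Q$ and $f$ is formally linearizable, then $a_0=0$ and $\Lambda=0$.
\end{Prop}

\begin{proof}
Since $n\le2n-3$, Corollary \ref{cMean} gives $a_0=0$. Since $e_m\circ L=\la^me_m$, the polynomial
\begin{equation}\label{GG}
G=\sum_{m\ne0}\frac{a_m}{\la^m-1}\,e_m
\end{equation}
satisfies $G\circ L-G=P_n$. Put $A=-G\circ L$, so that $A+P_n+G=0$. By \eqref{bch},
$$\f_G^{-1}\circ f\circ\f_G=L\circ\f_A\circ\f_P\circ\f_G=L\circ\f_{P'},$$
where
$$P'=A+P+G+\tfrac12\big(\{A,P_n\}+\{A,G\}+\{P_n,G\}\big)+\OO^{2n-1}.$$
Indeed, the brackets that involve $P-P_n$ have order at least $2n-1$, and the triple brackets have order at least $3n-4\ge2n-1$. Substituting $P_n=-A-G$ in the brackets gives
\begin{equation}\label{Pprime}
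P'=P-P_n+\tfrac12\{G\circ L,G\}+\OO^{2n-1}.
\end{equation}
In particular $P'\in\OO^{n+1}$. Corollary \ref{cMean}, with $l=n+1$, shows that $[P'_{2n-2}]=0$.

It remains to compute this mean value. The bracket $\{e_m,e_{m'}\}$ has mean value zero unless $m'=-m$, and
$$\{e_m,e_{-m}\}=-imn\,(zw)^{n-1}.$$
Moreover
$$\frac{\la^m-\la^{-m}}{(\la^m-1)(\la^{-m}-1)}=i\cot(\pi m\al).$$
Grouping $m$ with $-m$, we obtain
$$[\{G\circ L,G\}]=n\sum_{m=1}^nm\cot(\pi m\al)\,a_ma_{-m}\,(zw)^{n-1}.$$
Hence $[P'_{2n-2}]=\Lambda\,(zw)^{n-1}$.
\end{proof}

\section{Degenerate BNF along a family}\label{sFam}

\subsection{A linearization theorem}
Let $D\subset\C$ be either
\begin{itemize}
\item[(a)] a closed disc centered on $\R$ whose two real boundary points are Diophantine, or
\item[(b)] a single Diophantine number.
\end{itemize}
In case (a), let $\cR$ be the ring of functions holomorphic near $D$. In case (b), let $\cR=\C$.

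\begin{Prop}\label{pLin}
Let $f_\al=L+\OO^2$, $\al\in D$, be holomorphic near the origin. In case (a), assume that it is holomorphic in $(\al,z,w)$ near $D\times\{0\}$. Suppose that $f$ is formally linearizable over $\cR$.

Then there is $r>0$ such that every $f_\al$, $\al\in D$, is conjugate to $L$ by a map $\id+\OO^2$ holomorphic on $\Delta_r$. If $f_\al$ is real for real $\al$, so is the conjugacy.
\end{Prop}

Case (b) is R\"ussmann's theorem. In case (a) the conclusion includes the rational and the Liouville points of $D$. The proof is postponed to Section \ref{sProof}.

\subsection{Cancellation of the small divisors}
Let $f_\al$, $\al\in J$, be as in Theorem \ref{mB}. Choose a connected open set $W\subset\C$, with $W\cap\R=J$, such that $f$ extends holomorphically to a neighborhood of $W\times\{0\}$. Let $\cR_W$ be the ring of holomorphic functions on $W$.

\begin{Prop}\label{pPoles}
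The family $f$ is formally linearizable over $\cR_W$.
\end{Prop}

\begin{proof}
Let $S\subset J$ be the set of irrational $\al$ for which $f_\al$ is formally linearizable. By hypothesis $S$ has an accumulation point in $J$.

We show by induction on $n\ge3$ that $f$ is formally conjugate over $\cR_W$ to $L\circ\f_P$, where $P\in\OO^n$ has coefficients in $\cR_W$ and is real for $\al\in J$. This is clear for $n=3$. Assume it for $n$, and define $a_m$, $c$ and $\Lambda$ by \eqref{Pn} and \eqref{Lam}. Then $a_m,c\in\cR_W$, and $\Lambda$ is meromorphic on $W$.

By Proposition \ref{pCounter}, the holomorphic functions $a_0$ and $\Lambda\prod_{m=1}^n\sin(\pi m\al)$ vanish on $S$. Therefore
$$a_0\equiv0,\qquad\Lambda\equiv0.$$

Let $\al_0\in J$ be rational. If $m\al_0\in\Z$, the function $m\cot(\pi m\al)$ has a simple pole at $\al_0$ with residue $1/\pi$. Otherwise it is regular there. Since $P$ is real at $\al_0$, we get
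\begin{equation}\label{res}
0=\operatorname{Res}_{\al_0}\Lambda=\frac n{2\pi}\sum_{1\le m\le n,\ m\al_0\in\Z}|a_m(\al_0)|^2.
\end{equation}
So $a_m(\al_0)=a_{-m}(\al_0)=0$ whenever $m\al_0\in\Z$.

For $m\ne0$, the zeros of $\la^m-1$ in $W$ are simple, and they are the points $\al_0\in J$ with $m\al_0\in\Z$. Hence the polynomial $G$ of \eqref{GG} has its coefficients in $\cR_W$. It is real for $\al\in J$. By \eqref{Pprime}, conjugation by $\f_G$ replaces $P$ by a series in $\OO^{n+1}$, and the induction is complete.

The conjugacy used at step $n$ is $\id+\OO^{n-1}$. So the composition of all of them converges as a formal series, and it linearizes $f$.
\end{proof}

\subsection{Proof of Theorem \ref{mB}}
Diophantine numbers are dense. Hence every $\al\in J$ lies in a disc $D\subset W$ of type (a). Apply Propositions \ref{pPoles} and \ref{pLin}. \qed

\subsection{Proof of Theorem \ref{mC}}
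Cover $M$ by countably many charts on each of which an analytic linear symplectic change of coordinates gives $Df_t(0)=R_{\al(t)}$, with $\al(t)$ analytic. It is enough to treat one chart.

Clearing the denominators in the Birkhoff invariants gives analytic functions $b_j(t)$ with the following property: if $\al(t)\notin\Q$, then $f_t$ is twist if and only if some $b_j(t)\neq0$.

Let $B$ be the set of $t$ such that $\al(t)\notin\Q$ and $f_t$ is neither twist nor linearizable. Suppose that $\al(B)$ is uncountable. Among the connected analytic submanifolds $\Sigma$ for which $\al(B\cap\Sigma)$ is uncountable, choose one of least dimension. We may assume that it is a coordinate ball.

Let $u\not\equiv0$ be analytic on $\Sigma$. At a zero of $u$ of order $k$, some derivative of $u$ of order $k-1$ vanishes and has a non-zero differential. So $\{u=0\}$ is contained in countably many connected analytic hypersurfaces of $\Sigma$. By minimality, $\al(B\cap\{u=0\})$ is countable.

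We use this twice. First, each $b_j$ vanishes on $B$, so its real and imaginary parts vanish identically on $\Sigma$. Second, $\al$ is not constant on $\Sigma$, so one of its partial derivatives is non-zero at some $t_0\in B\cap\Sigma$.

Take an analytic arc in $\Sigma$ through $t_0$ that is parametrized by $\al$. No irrational member of this family is twist. By Theorem \ref{mB}, $f_{t_0}$ is linearizable, which contradicts $t_0\in B$. \qed

\section{Transcendental multipliers can be moved}\label{sDef}

\subsection{A deformation lemma}

\begin{Lem}\label{lDef}
Let $t^0\in\R^s$ and $T\in\Q[t_1,\dots,t_s]$, and suppose that $u_0=T(t^0)$ is transcendental. Then there is a real analytic curve $u\mapsto t(u)$, defined near $u_0$, such that
\begin{itemize}
\item[(i)] $t(u_0)=t^0$ and $T(t(u))=u$;
\item[(ii)] for all $u$ outside a countable set, there is a field embedding $\s_u:\Q(t^0)\to\R$ with $\s_u(t^0_i)=t_i(u)$ for all $i$.
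\end{itemize}
\end{Lem}

\begin{proof}
Complete $u_0$ to a transcendence basis of $k=\Q(t^0)$. Let $k_0$ be the field generated by the other elements of this basis. By the primitive element theorem, $k=k_0(u_0)(\xi_0)$ for some $\xi_0\in k$.

Let $p(u,\xi)\in k_0(u)[\xi]$ be such that $p(u_0,\cdot)$ is the minimal polynomial of $\xi_0$. Write $t_i^0=Q_i(u_0,\xi_0)$ with $Q_i\in k_0(u)[\xi]$. The coefficients of $p$ and of the $Q_i$ are real rational functions of $u$. They are regular at $u_0$, because $u_0$ is transcendental over $k_0$.

Since $\p_\xi p(u_0,\xi_0)\ne0$, the equation $p(u,\xi)=0$ has a real analytic solution $\xi(u)$ with $\xi(u_0)=\xi_0$. Put $t_i(u)=Q_i(u,\xi(u))$.

The field $k_0$ is countable, so all but countably many $u$ are transcendental over it. For such $u$, the assignment $u_0\mapsto u$, $\xi_0\mapsto\xi(u)$ defines an embedding $\s_u$ that is the identity on $k_0$. This proves (ii). It also gives $T(t(u))=\s_u(u_0)=u$ for these $u$, and then for all $u$ by continuity.
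\end{proof}

\subsection{Germs of finite type}
We say that a pair $(f,\rho)$ is of {\it finite type} if it is the member $t=t^0$ of an analytic family $(f_t,\rho_t)$, $t\in\R^s$ near $t^0$, such that $f_t(0)=0$ and each Taylor coefficient of $f_t$ and $\rho_t$ at the origin belongs to $\Q[t]$. The other members of the family need not preserve any area form. Noetherian pairs are of finite type, by Proposition \ref{pNoeth}.

\begin{Prop}\label{pMove}
Let $(f,\rho)$ be of finite type, with $f$ preserving the area form $\rho\,dx\wedge dy$. Suppose that the origin is elliptic with a transcendental multiplier, and that $f$ is not twist.

Then there is an analytic curve $t(u)$ through $t^0$, with $\tr Df_{t(u)}(0)=u$, along which every $f_{t(u)}$ is linearizable. In particular $f$ is linearizable.
\end{Prop}

\begin{proof}
The trace $T(t)=\tr Df_t(0)$ belongs to $\Q[t]$, and $T(t^0)=\la+\la^{-1}$ is a transcendental number in $(-2,2)$. Let $t(u)$ be given by Lemma \ref{lDef}, and call $u$ {\it generic} if $\s_u$ exists. For generic $u$, the Taylor series of $(f_{t(u)},\rho_{t(u)})$ is obtained by applying $\s_u$ to the coefficients of $(f,\rho)$.

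{\it Invariance of the area.} The identity $(\rho\circ f)\det Df=\rho$ amounts to polynomial relations over $\Q$ between the Taylor coefficients. It therefore holds for $(f_{t(u)},\rho_{t(u)})$ when $u$ is generic, and for all $u$ by continuity.

{\it Formal linearizability.} There are a formal diffeomorphism $h$ and a linear map $A$, both with complex coefficients, such that $f\circ h=h\circ A$. These coefficients generate a countable extension of $\Q(t^0)$. For generic $u$, the embedding $\s_u$ extends to an embedding of this extension into $\C$, because $\C$ is algebraically closed and has uncountable transcendence degree. Applying it to the equation, we see that $f_{t(u)}$ is formally linearizable. Moreover $u=\s_u(u_0)$ is transcendental, so the rotation number of $f_{t(u)}$ is irrational.

{\it Reduction to Theorem \ref{mB}.} The change of coordinates
$$(x,y)\mapsto\Big(\int_0^x\rho_{t(u)}(x',y)\,dx',\ y\Big)$$
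is analytic in $u$ and makes the area form standard. After a further linear symplectic change, analytic in $u$, the linear part is $R_{\al(u)}$, where $2\cos2\pi\al(u)=u$. Since $\al'(u)\neq0$, we may take $\al$ as the parameter. The members of the family that are not twist are dense, and Theorem \ref{mB} concludes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{mA}}
We need the following case of the lower bound for linear forms in logarithms \cite[Theorem 3.1]{Ba}, applied to $m\log\la-2p\log(-1)$.

\begin{Baker}
If $\al\in\R\setminus\Q$ and $e^{2\pi i\al}$ is algebraic, then $\al$ is Diophantine.
\end{Baker}

If $f$ is twist, Moser's theorem applies. Suppose that it is not, so that it is formally linearizable. If $\la$ is algebraic, then $\al$ is Diophantine, and $f$ is linearizable by case (b) of Proposition \ref{pLin}. If $\la$ is transcendental, then $f$ is linearizable by Propositions \ref{pNoeth} and \ref{pMove}. In both cases a neighborhood of the origin is filled by invariant circles. \qed

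\section{H\'enon maps, standard maps and oscillators}\label{sEx}

\subsection{Proof of Theorem \ref{mD}}
The second assertion follows from the first by the theorem of Baker and Feldman.

Center the coordinates at the successive points of the orbit. The return map becomes a composition $f$ of finitely many maps
$$(v,v')\mapsto(F_i(v)-v',\,v),\qquad F_i(0)=0.$$
For a H\'enon map, $F_i$ is a polynomial of degree $d_i\ge2$. A standard map is equivalent to the recurrence $x_{n+1}-2x_n+x_{n-1}=V(x_n)$, so in that case
$$F_i(v)=2v+\sum_{j=1}^{d}\big(c_{ij}\sin jv+s_{ij}(\cos jv-1)\big).$$
Take the coefficients of the $F_i$ as the parameter $t$. This exhibits $(f,1)$ as a pair of finite type, and each $f_t$ is an analytic diffeomorphism of the whole plane.

Suppose that the multiplier is transcendental and that $f$ is not twist. By Proposition \ref{pMove}, there are parameters $t$ arbitrarily close to $t^0$ for which $f_t$ is linearizable with a rational rotation number. For such $t$, some iterate $f_t^q$ is the identity near $0$, and hence on $\R^2$. Every solution of
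$$v_{n+1}=F_n(v_n)-v_{n-1},$$
with the $F_n$ repeated periodically, then has one and the same period $\ell\ge1$.

Consider the solution with $v_0=0$ and $v_1=\zeta$. In the H\'enon case the degrees $d_i$ are unchanged for $t$ near $t^0$. So the degree of $v_n$ in $\zeta$ increases strictly with $n\ge1$, and $v_\ell\not\equiv0$. In the standard case $F_n(v)-2v$ is bounded on $\R$, so $v_\ell=\ell\zeta+O(1)$ as $\zeta\to+\infty$. Both conclusions contradict $v_\ell=v_0$. \qed

\subsection{Proof of Theorem \ref{mE}}
Let $t^0$ consist of $\omega$ and the coefficients of $K$. Letting them vary gives Hamiltonians $H_t$, whose time $2\pi$ maps $f_t$ form an analytic family with linear part $R_{-\omega}$.

For irrational $\omega$, a formal symplectic change of variables, periodic in $\theta$, takes $H_t$ to
$$\omega zw+\sum_{j\ge2}\gamma_j(t)(zw)^j.$$
Its construction uses only Poisson brackets and division by numbers $i(m\omega+l)$, with $(m,l)\in\Z^2\setminus\{0\}$. So each $\gamma_j$ is a rational function of $t$ over $\Q(i)$, regular at irrational $\omega$. The Birkhoff invariants of $f_t$ are the numbers $2\pi\gamma_j(t)$.

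Suppose that $f_{t^0}$ is not twist. If $\omega$ is algebraic, it is Diophantine by Liouville's inequality, and case (b) of Proposition \ref{pLin} applies. If $\omega$ is transcendental, apply Lemma \ref{lDef} with $T=\omega$, and extend $\s_u$ by $\s_u(i)=i$. For all but countably many $u$ we get
$$\gamma_j(t(u))=\s_u(\gamma_j(t^0))=0\qquad\text{for all }j.$$
Theorem \ref{mB} then shows that $f_{t^0}$ is linearizable. \qed

\section{Proof of the linearization theorem}\label{sProof}

This section proves Proposition \ref{pLin}. In case (b) we let $\p D=D$. We write $\|u\|_r$ for the supremum of $|u|$ on $D\times\Delta_r$.

\subsection{Small divisors on the boundary}

\begin{Lem}\label{lBd}
There are $0<\gamma\le1$ and $\tau>0$ such that
$$|\la^\mu-1|\ge\gamma|\mu|^{-\tau}\qquad\text{for all }\al\in\p D,\ \mu\in\Z\setminus\{0\}.$$
\end{Lem}

\begin{proof}
There is a constant $c_0>0$ such that
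$$|e^{2\pi i\zeta}-1|\ge c_0\min(1,\dist(\zeta,\Z))\qquad\text{for all }\zeta\in\C.$$
This settles case (b). In case (a), let $\al=a+ib\in\p D$, and let $e$ be a nearest real point of $\p D$. Then $|a-e|\le|b|$. So for every integer $p$,
$$|\mu e-p|\le|\mu a-p|+|\mu b|\le2|\mu\al-p|.$$
Since $e$ is one of two Diophantine numbers, the lemma follows.
\end{proof}

\subsection{The inductive step}
We construct maps $f_n=L\circ(\id+F_n)$, formally linearizable over $\cR$, with $f_0=f$ and
$$F_n\in\OO^{m+1},\qquad m=2^n.$$

By Lemma \ref{lHom}, there is a polynomial $g_n\in\OO^{m+1}$ of degree at most $2m$, with coefficients in $\cR$, such that $\cD g_n=F_n^{\le2m}$. We take its resonant coefficients equal to zero. Put
$$\tilde g_n=L^{-1}\circ g_n\circ L=g_n+F_n^{\le2m},$$
and let $f_{n+1}=(\id+g_n)^{-1}\circ f_n\circ(\id+g_n)$. Then
\begin{equation}\label{step}
\id+F_{n+1}=(\id+\tilde g_n)^{-1}\circ(\id+F_n)\circ(\id+g_n).
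\end{equation}
It follows that $F_{n+1}=g_n+F_n-\tilde g_n+\OO^{2m+1}\in\OO^{2m+1}$, as required. Note that $L$ does not appear in \eqref{step}. So it does not matter that $L$ fails to preserve the polydiscs when $\al$ is not real.

Set
$$\s_n=2^{-n/2},\qquad\eta_n=2\gamma^{-1}(2m+1)^{\tau+2}e^{-\s_nm}.$$
Since $\s_nm=2^{n/2}$, there is $n_0$ such that $\s_n\le\frac1{10}$ and $\eta_n\le\frac{\s_n}{10}$ for all $n\ge n_0$.

\begin{Lem}\label{lStep}
Let $n\ge n_0$. Suppose that $F_n$ is holomorphic on $\Delta_r$ for each $\al\in D$, with $\|F_n\|_r\le r$. Put $r'=(1-4\s_n)r$. Then $\id+g_n$ maps $\Delta_{r'}$ into $\Delta_r$, the map $F_{n+1}$ is holomorphic on $\Delta_{r'}$, and $\|F_{n+1}\|_{r'}\le r'$.
\end{Lem}

\begin{proof}
We drop the index $n$ from $F_n$, $g_n$, $\tilde g_n$, $\s_n$ and $\eta_n$. By Cauchy's estimate, a coefficient of degree $l$ of $F$ is at most $r^{1-l}$. If it is not resonant, the corresponding coefficient of $g$ is its quotient by $\la^\mu-1$, where $0<|\mu|\le2m+1$.

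This quotient belongs to $\cR$. By the maximum principle and Lemma \ref{lBd}, it is therefore bounded by
$$\gamma^{-1}(2m+1)^\tau r^{1-l}$$
on the whole of $D$.

Each component of $g$ and of $F^{\le2m}$ has at most $(2m+1)^2$ monomials, all of degree greater than $m$. Using the Schwarz lemma for $F$ itself, we obtain
$$\|F\|_{(1-\s)r},\ \|g\|_{(1-\s)r},\ \|\tilde g\|_{(1-\s)r}\ \le\ \eta r.$$
Hence $\id+g$ maps $\Delta_{r'}$ into $\Delta_{r'+\eta r}$, and $(\id+F)\circ(\id+g)$ maps $\Delta_{r'}$ into $\Delta_{(1-3\s)r}$.

By Cauchy's estimate, $\tilde g$ has Lipschitz constant at most $\eta/\s\le\frac1{10}$ on the closure of $\Delta_{(1-2\s)r}$. The contraction principle gives a holomorphic inverse of $\id+\tilde g$ on $\Delta_{(1-3\s)r}$, at distance at most $\eta r$ from the identity. Now \eqref{step} yields
$$\|F_{n+1}\|_{r'}\le3\eta r\le r'.\qedhere$$
\end{proof}

\subsection{Convergence}
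The map $f_{n_0}$ is obtained from $f$ by finitely many polynomial conjugacies with coefficients in $\cR$, and $F_{n_0}\in\OO^2$. So $\|F_{n_0}\|_{r_{n_0}}\le r_{n_0}$ for some small $r_{n_0}>0$. Lemma \ref{lStep} then applies for all $n\ge n_0$, with $r_{n+1}=(1-4\s_n)r_n$. As $\sum\s_n<\infty$, these radii decrease to a limit $r_\infty>0$.

The maps
$$(\id+g_{n_0})\circ\dots\circ(\id+g_n)$$
send $\Delta_{r_\infty}$ into $\Delta_{r_{n_0}}$, and each of their Taylor coefficients is eventually independent of $n$. So they converge locally uniformly on $\Delta_{r_\infty}$. The limit conjugates $f_{n_0}$ to $L$ formally, hence as a germ. Composing with the first $n_0$ conjugacies, we obtain a linearization of $f$.

Finally, suppose that $f_\al$ is real for real $\al$. For irrational $\al$, the polynomial $g_n$ is the only solution of $\cD g_n=F_n^{\le2m}$ without resonant terms, so it is real if $F_n$ is. By continuity the same holds for rational $\al$. Thus the linearization is real. \qed

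\section{Appendix. Noetherian germs}

Call {\it Noetherian algebra} a finitely generated $\R$-algebra of analytic germs that contains the coordinates and is closed under partial differentiation.

\subsection{Closure properties}
Two Noetherian algebras generate a third one. If $u$ lies in a Noetherian algebra and does not vanish at the base point, we may adjoin $1/u$, because $\p(1/u)=-(1/u)^2\p u$. The algebras $\R[x,e^x]$, $\R[x,\sin x,\cos x]$ and $\R[x,1/x,\log x]$ are Noetherian.

{\it Composition.} Suppose that the components of $v$ lie in a Noetherian algebra $\mathcal B$, and let $\mathcal A$ be a Noetherian algebra at the image point. By the chain rule, $\mathcal B$ and the germs $a\circ v$, $a\in\mathcal A$, generate a Noetherian algebra.

{\it Inversion.} If $v$ is moreover a local diffeomorphism, adjoin $1/\det Dv$ to $\mathcal B$. The germs $b\circ v^{-1}$, $b\in\mathcal B$, then form a Noetherian algebra, which contains the components of $v^{-1}$. Implicit functions are a special case of this.

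{\it Algebraic functions.} By the Artin--Mazur theorem \cite[\S8.4]{BCR}, an analytic algebraic germ is a polynomial in $x$ and $y(x)$, where $y(x)$ solves a polynomial system $P(x,y)=0$ with $\p_yP$ invertible. It is therefore Noetherian.

Cases (a) and (b) of Corollary \ref{cEx} now follow from Theorem \ref{mA}. For (c), let $\Gamma(s)$ parametrize the boundary and let $\vartheta$ be the angle with the normal. The billiard map is given by the implicit function theorem, and it preserves $|\Gamma'(s)|\cos\vartheta\,ds\wedge d\vartheta$. The map and this density are both Noetherian.

\subsection{Deformation}

\begin{Prop}\label{pNoeth}
If $f:(\R^2,0)\to(\R^2,0)$ and $\rho$ are Noetherian, then $(f,\rho)$ is of finite type.
\end{Prop}

\begin{proof}
Choose generators $u=(u_1,\dots,u_p)$ of a Noetherian algebra, with $(u_1,u_2)=f$ and $u_3=\rho$. There are polynomial vector fields $Y_1,Y_2$ on $\R^p$ such that
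$$\p_xu=Y_1(u),\qquad\p_yu=Y_2(u).$$
Let $t^0$ consist of the point $u(0)$ and the coefficients of $Y_1$ and $Y_2$. A nearby value $t$ defines a point $u^t$ and vector fields $Y_1^t,Y_2^t$, which need not commute.

Let $U(t,x,y)$ be the image of $u^t$ under the time one map of $xY_1^t+yY_2^t$. It is analytic near $(t^0,0,0)$, and
$$U(t,x,y)=\sum_{n\ge0}\frac1{n!}\big((xY_1^t+yY_2^t)^n\id\big)(u^t),$$
where the vector fields act as derivations. So the Taylor coefficients of $U$ in $(x,y)$ belong to $\Q[t]$.

The curve $s\mapsto u(sx,sy)$ is an orbit of $xY_1+yY_2$, and hence $U(t^0,\cdot)=u$. The required family is
$$f_t=(U_1-u^t_1,\ U_2-u^t_2),\qquad\rho_t=U_3.\qedhere$$
\end{proof}

\end{document}
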